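\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[nameinlink,capitalise,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal O}

\title{Rigid simply connected surfaces without a real structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kharlamov and Kulikov found rigid complex surfaces that admit no
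antiholomorphic automorphism; their examples are ball quotients. We
construct infinitely many rigid surfaces of general type that are
simply connected and admit no antiholomorphic automorphism. Hence a
simply connected surface need not be deformation equivalent to its
complex conjugate, or to any surface defined over $\mathbb R$. This
disproves a conjecture of Finashin.
\end{abstract}

\maketitle

\section{Introduction}

A compact complex surface $X$ and its conjugate $\overline X$ have the
same underlying oriented four-manifold, but they need not be deformation
equivalent. Kharlamov and Kulikov \cite{KK} showed this with ball
quotients, among them the fake projective planes. Catanese \cite{Cat03}
and Bauer--Catanese--Grunewald \cite{BCG} did so with quotients of
products of curves. In these examples an infinite fundamental group
controls the complex structure. Catanese and Wajnryb \cite{CW} found
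simply connected surfaces that are diffeomorphic and not deformation
equivalent, but their deformation classes do contain real surfaces.
Finashin \cite{Fin} conjectured that every deformation class of simply
connected algebraic surfaces contains a real surface, and indeed one
whose quotient by conjugation is completely decomposable (a connected
sum of copies of $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$).

The argument of Kharlamov and Kulikov rests on rigidity. Bauer and
Catanese \cite{BC18} observed that the rigid surfaces of general type
known at the time were all aspherical, and asked for examples of a
different kind. Further constructions have appeared since
\cite{BP,BBP,SU}, but as far as we know the existence of a simply
connected one has remained open. In their study of the
Cartwright--Steger surface, Stipsicz and Szab\'o \cite{SSz} showed that
a single involution with fixed points can reduce a large fundamental
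group to $\Z$. We likewise use an involution to remove the fundamental group
altogether, while keeping the surface rigid.

A surface $X$ will be called \emph{rigid} if $H^1(X,T_X)=0$. A
\emph{real structure} on $X$ is an antiholomorphic involution.

\begin{theorem}\label{thm:main}
There are smooth complex projective surfaces $X$, with $K_X$ ample and
$K_X^2$ arbitrarily large, such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ is simply connected;
\item $X$ is rigid;
\item $X$ has no antiholomorphic automorphism.
\end{enumerate}
\end{theorem}

Rigidity passes property (c) on to the whole deformation class.

\begin{corollary}\label{cor:deformation}
The simply connected surfaces of \cref{thm:main} are not deformation
equivalent to their conjugates, nor to any surface with a real
structure. In particular, Finashin's conjecture is false.
\end{corollary}

\begin{remark}
We do not decide whether $X$ has an orientation preserving
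diffeomorphism taking $K_X$ to $-K_X$. For the ball quotients of
\cite{KK} this is excluded by the fundamental group.
\end{remark}

We first build a rigid simply connected surface $S$ by dividing an ample
divisor in a product of three hyperelliptic curves by an involution. As
in \cite{SSz}, Armstrong's theorem \cite{Armstrong} bounds $\pi_1(S)$
from above by way of a coequalizer. In our case what survives is the
space of nonconstant solutions of a linear system over $\F_2$. The same
system over $\C$ governs the equivariant deformations of $S$. The
surface $S$ is still real, and $X$ is a double cover of $S$ branched
along a rigid curve that breaks the symmetry.

The construction of $S$ is a higher genus version of Inoue's description
\cite{Inoue} of the Burniat surfaces, whose fundamental groups were
computed from Armstrong's theorem in \cite{BC11}. The deformation theory
of abelian covers that we use is due to Catanese and Pardini
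\cite{Cat84,Pardini}. The idea of passing from the deformations of a
plane configuration to those of an abelian cover appears in
\cite{Vakil,BC18,BBP}.

\section{The surface $S$ and its two models}\label{sec:model}

Throughout, $\{i,j,k\}=\{1,2,3\}$, and we do not distinguish between
divisor classes and line bundles.

\subsection{Three pencils on a del Pezzo surface}

Let $Z_0$ be the blow-up of $\CP^2$ at the coordinate points
$P_1,P_2,P_3$. Write $H$ for the class of a line, $e_i$ for the
exceptional curve over $P_i$, and $\ell_i=H-e_j-e_k$ for the proper
transform of the line $P_jP_k$. The functions
\[
 x_1=X_2/X_3,\qquad x_2=X_3/X_1,\qquad x_3=X_1/X_2
\]
embed $Z_0$ in $(\CP^1)^3$ as the closure of the torus $x_1x_2x_3=1$, a
divisor of tridegree $(1,1,1)$. The fibers of $x_i\colon Z_0\to\CP^1$
come from the lines through $P_i$, and the singular ones lie over $0$
and $\infty$. Their classes $F_i=H-e_i$ satisfy
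\[
 F_i^2=0,\qquad F_i\cdot F_j=1,\qquad -K_{Z_0}=F_1+F_2+F_3 .
\]

\begin{definition}
Let $n$ be odd and let $\mu_n$ be the group of $n$-th roots of unity. A
triple of subsets $A_i\subset\mu_n$ of even cardinalities $2\alpha_i$ is
\emph{admissible} if
\[
 2\alpha_i>\tfrac34n\qquad\text{and}\qquad|\alpha_i-\alpha_j|\ge3
 \quad\text{for all }i\ne j .
\]
\end{definition}

For example, any three subsets of $\mu_{53}$ with $52$, $46$ and $40$
elements form an admissible triple. Admissibility forces $n\ge53$ and
$\alpha_i\ge20$. Fix an admissible triple and put
\[
 T=\{(a_1,a_2,a_3)\in A_1\times A_2\times A_3\mid a_1a_2a_3=1\}
 \subset Z_0 .
\]
For $a\in A_i$ let $t_a$ be the number of points of $T$ with $x_i=a$.
Here and below an element of $A_i$ is understood to carry its index $i$.
Since $2\alpha_j+2\alpha_k>n$ we have $t_a\ge1$, and
\begin{equation}\label{eq:sparse}
 t_a\le\min(2\alpha_j,2\alpha_k)\le\alpha_j+\alpha_k-3 .
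\end{equation}

\begin{lemma}\label{lem:linear}
Let $\Bbbk$ be $\F_2$ or $\C$, and let $u_i\colon A_i\to\Bbbk$ be
functions with
\begin{equation}\label{eq:linear}
 u_1(a_1)+u_2(a_2)+u_3(a_3)=0\qquad\text{for all }(a_1,a_2,a_3)\in T .
\end{equation}
Then $u_1,u_2,u_3$ are constant.
\end{lemma}

\begin{proof}
Let $r\in\mu_n$, and suppose that $a,ra,a',ra'\in A_1$. Each of the
conditions
\[
 b\in A_2,\qquad b/r\in A_2,\qquad (ab)^{-1}\in A_3,\qquad
 (a'b)^{-1}\in A_3
\]
excludes fewer than $n/4$ elements $b\in\mu_n$, so some $b$ satisfies all
four. Then \eqref{eq:linear} gives
\[
 u_1(ra)-u_1(a)=u_2(b)-u_2(b/r)=u_1(ra')-u_1(a').
\]
Thus $\theta(r)=u_1(ra)-u_1(a)$ does not depend on $a$. For any
$r,r'\in\mu_n$ there is an $a$ with $a,ra,rr'a\in A_1$, so $\theta$ is
defined everywhere and is a homomorphism from $\mu_n$ to the additive
group of $\Bbbk$. As $n$ is invertible in $\Bbbk$, we get $\theta=0$.
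Hence $u_1$ is constant, and the same argument applies to $u_2$ and
$u_3$.
\end{proof}

Let $\beta\colon Z\to Z_0$ be the blow-up of $T$, with exceptional curves
$E_p$, and put $E=\sum_{p\in T}E_p$. For $a\in A_i$ let $D_a\subset Z$ be
the proper transform of the fiber $x_i=a$, and set
\[
 D_i=\sum_{a\in A_i}D_a\sim2\alpha_iF_i-E,\qquad D=D_1+D_2+D_3 .
\]
Each $D_i$ is a disjoint union of smooth rational curves, and $D$ has
normal crossings.

\subsection{A holomorphic involution}

Let $C_i\to\CP^1$ be the double cover branched over $A_i$, with
hyperelliptic involution $\iota_i$. Let
\[
 V\subset C_1\times C_2\times C_3
\]
be the preimage of $Z_0$. It is an ample divisor, and it is invariant
under $\iota=(\iota_1,\iota_2,\iota_3)$.

Away from $T$, the surface $V$ is smooth and $\iota$ acts freely on it.
Over $p=(a_1,a_2,a_3)\in T$ there is a single point of $V$. In the local
coordinates $w_i$ given by $w_i^2=\log(x_i/a_i)$, the surface is the node
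$w_1^2+w_2^2+w_3^2=0$ and $\iota$ acts by $-1$. Let $\widehat V$ be the
blow-up of $V$ at these nodes. The involution $\iota$ fixes the
exceptional conics pointwise, so
\[
 S=\widehat V/\langle\iota\rangle
\]
is smooth. The map $S\to V/\langle\iota\rangle$ contracts one smooth
rational curve for each point of $T$.

In the chart $w_1=s$, $w_2=sv_2$, $w_3=sv_3$, the surface $S$ has
coordinates $(s^2,v_2,v_3)$ with $1+v_2^2+v_3^2=0$, while $Z$ has
coordinates $(s^2,v_2^2,v_3^2)$. Consequently there is a finite map
\[
 f\colon S\longrightarrow Z .
\]
It is a Galois cover with group
$\langle\iota_1,\iota_2,\iota_3\rangle/\langle\iota\rangle\cong(\Z/2)^2$,
branched exactly along $D$. The inertia group of $D_i$ is generated by
the image of $\iota_i$. We use the following description of such covers.

\begin{theorem}[Catanese, Pardini \cite{Cat84,Pardini}]\label{thm:covers}
Let $f\colon S\to Z$ be a $(\Z/2)^2$-cover of smooth projective surfaces,
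whose three involutions correspond to smooth branch divisors $D_i$ with
normal crossing sum $D$. There are line bundles $L_i$ with
$2L_i\sim D_j+D_k$ such that $2K_S\sim f^*(2K_Z+D)$ and
\[
 f_*\OO_S=\OO_Z\oplus\bigoplus_iL_i^{-1},\qquad
 f_*T_S=T_Z(-\log D)\oplus\bigoplus_iT_Z(-\log D_i)\otimes L_i^{-1}.
\]
If $g\colon X\to S$ is the double cover defined by a line bundle $L$ and
a smooth curve $C\in|2L|$, then $2K_X\sim g^*(2K_S+C)$ and
$g_*T_X=T_S(-\log C)\oplus(T_S\otimes L^{-1})$.
\end{theorem}

The Picard group of our $Z$ is torsion free, so
\begin{equation}\label{eq:L}
 L_i=\alpha_jF_j+\alpha_kF_k-E .
\end{equation}

\begin{proposition}\label{prop:ample}
The class $\Lambda=2K_Z+D$ is ample, hence so is $K_S$. Moreover
$\Lambda\cdot E_p=1$ for $p\in T$, and $\Lambda\cdot C>3$ for every other
irreducible curve $C\subset Z$.
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{eq:Lambda}
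 \Lambda=\sum_i(2\alpha_i-2)F_i-E
 =\tfrac13D+\sum_i\bigl(\tfrac43\alpha_i-2\bigr)F_i .
\end{equation}
The first expression gives $\Lambda\cdot E_p=1$. For $a\in A_i$ it gives,
together with \eqref{eq:sparse},
\begin{equation}\label{eq:LambdaD}
 \Lambda\cdot D_a=2\alpha_j+2\alpha_k-4-t_a\ge\alpha_j+\alpha_k-1 .
\end{equation}
Any other curve $C$ has $D\cdot C\ge0$ and $(F_1+F_2+F_3)\cdot C\ge1$, so
the second expression gives $\Lambda\cdot C>3$. That expression is
effective, so $\Lambda^2>0$, and the Nakai--Moishezon criterion applies.
\end{proof}

\section{The fundamental group of $S$}\label{sec:pi1}

Collapsing a two-sphere does not change the fundamental group, so
$\pi_1(S)\cong\pi_1(V/\langle\iota\rangle)$. We write
$V/\langle\iota\rangle$ as an orbit space of a simply connected space.

\subsection{The coequalizer of the hyperelliptic involution}

Let $\widetilde C_i$ be the universal cover of $C_i$, and let $\Delta_i$
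be the group of all lifts of the identity and of $\iota_i$ to
$\widetilde C_i$. It is the orbifold fundamental group of
$C_i/\langle\iota_i\rangle$, so it is generated by involutions $s_a$,
$a\in A_i$, where $s_a$ fixes a point lying over $a$. The homomorphism
$\varepsilon_i\colon\Delta_i\to\F_2$ with $\varepsilon_i(s_a)=1$ has
kernel $\Pi_i=\pi_1(C_i)$. The next lemma identifies the largest quotient
of $\Pi_i$ on which all the $s_a$ act trivially.

\begin{lemma}\label{lem:coeq}
The normal subgroup of $\Delta_i$ generated by the commutators
$[\gamma,s_a]$, with $\gamma\in\Pi_i$ and $a\in A_i$, is
$[\Delta_i,\Delta_i]$.
\end{lemma}

\begin{proof}
Modulo this subgroup, $\Pi_i$ commutes with the generators $s_a$, so it
becomes central. A group with a central subgroup of index at most two is
abelian.
\end{proof}

\subsection{The upper bound}

By the Lefschetz theorem, an ample effective divisor in a smooth
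projective threefold has the same fundamental group as the threefold,
whether or not the divisor is smooth \cite[\S3.1]{Laz}. Therefore the
preimage $\widetilde V$ of $V$ in
$\widetilde C_1\times\widetilde C_2\times\widetilde C_3$ is connected and
simply connected. We have $V/\langle\iota\rangle=\widetilde V/\Gamma$,
where
\[
 \Gamma=\{(\gamma_1,\gamma_2,\gamma_3)\in
 \Delta_1\times\Delta_2\times\Delta_3\mid
 \varepsilon_1(\gamma_1)=\varepsilon_2(\gamma_2)=\varepsilon_3(\gamma_3)\}.
\]

\begin{theorem}[Armstrong \cite{Armstrong}]\label{thm:Armstrong}
Suppose that $\Gamma$ is a discontinuous group of homeomorphisms of a
locally compact metric space $\widetilde V$ which is path connected and
simply connected. Then $\pi_1(\widetilde V/\Gamma)\cong\Gamma/N$, where
$N$ is generated by the elements that have a fixed point.
\end{theorem}

\begin{proposition}\label{prop:pi1}
The surface $S$ is simply connected.
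\end{proposition}

\begin{proof}
For $p=(a_1,a_2,a_3)\in T$ the element
$s_p=(s_{a_1},s_{a_2},s_{a_3})\in\Gamma$ fixes a point over $p$, and this
point lies in $\widetilde V$. Thus $s_p\in N$, and for $\gamma\in\Pi_1$
\[
 \bigl([\gamma,s_{a_1}],1,1\bigr)=\bigl[(\gamma,1,1),s_p\bigr]\in N .
\]
Every $a_1\in A_1$ occurs in some $p\in T$, and $\Gamma$ projects onto
$\Delta_1$. By \cref{lem:coeq}, $N$ contains $[\Delta_1,\Delta_1]$, and
similarly for the other two factors. So $\Gamma/N$ is a quotient of the
image of $\Gamma$ in the $\F_2$-vector space
$\bigoplus_i\Delta_i^{\mathrm{ab}}$.

Any homomorphism $\Gamma/N\to\F_2$ is therefore induced by a homomorphism
$u\colon\Delta_1\times\Delta_2\times\Delta_3\to\F_2$ vanishing on all the
$s_p$. The functions $u_i(a)=u(s_a)$, $a\in A_i$, satisfy
\eqref{eq:linear}. By \cref{lem:linear} they are constants $c_i$, with
$c_1+c_2+c_3=0$. Then $u=\sum_ic_i\varepsilon_i$ vanishes on $\Gamma$.
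It follows that the vector space $\Gamma/N$ is zero.
\end{proof}

\section{The deformations of $S$}\label{sec:rigid}

We show that each summand of $f_*T_S$ in \cref{thm:covers} has vanishing
first cohomology.

\subsection{The invariant summand}

\begin{proposition}\label{prop:invariant}
$H^1(Z,T_Z(-\log D))=0$.
\end{proposition}

\begin{proof}
The curve $E_p$ meets $D$ transversely in three points. Hence the
restriction of $T_Z(-\log D)$ to $E_p$ is an extension of the normal
bundle $\OO(-1)$ by $T_{E_p}\otimes\OO(-3)=\OO(-1)$. Its twists by
$\OO(-mE_p)$, $m\ge0$, have no $H^1$, and the theorem on formal functions
gives $R^1\beta_*T_Z(-\log D)=0$.

The sheaf $\mathcal T=\beta_*T_Z(-\log D)$ consists of the vector fields
on $Z_0$ tangent to all the fibers $\beta(D_a)$; such a field vanishes on
$T$ and so lifts to $Z$. Let $\mathcal N$ be the image of $T_{Z_0}$ in the
direct sum of the normal bundles of these fibers. Since
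$H^1(Z_0,T_{Z_0})=0$, we get an exact sequence
\[
 H^0(Z_0,T_{Z_0})\longrightarrow H^0(Z_0,\mathcal N)\longrightarrow
 H^1(Z_0,\mathcal T)\longrightarrow0 .
\]
For $a\in A_i$ the form $dx_i/x_i$ trivializes the normal bundle of
$\beta(D_a)$. A section of $\mathcal N$ is thus given by numbers
$u_i(a)\in\C$. Near a point of $T$ it comes from a vector field, and
$\sum_idx_i/x_i=0$, so these numbers satisfy \eqref{eq:linear}. By
\cref{lem:linear} the $u_i$ are constants with sum zero. Such a section
comes from the action of the torus on $Z_0$. Therefore
$H^1(Z_0,\mathcal T)=0$, and the Leray spectral sequence finishes the
proof.
\end{proof}

\subsection{The remaining summands}

We state the vanishing criterion in a form that will also serve in
\cref{sec:completion}. Let $B$ be a smooth projective surface,
$W\subset B$ a finite set, and $Y_1,\dots,Y_r\subset B$ smooth curves
whose union has normal crossings outside $W$. Assume that the $m_p$
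curves through $p\in W$ have distinct tangents there. Let
$\rho\colon Z\to B$ be the blow-up of $W$, with exceptional curves $E_p$,
and let $Y$ be the proper transform of $Y_1+\dots+Y_r$.

\begin{lemma}\label{lem:vanishing}
Let $N=\rho^*N_B+\sum_{p\in W}n_pE_p$, where $n_p\le1$ and $n_p<m_p$ for
all $p$. Put $\mathcal I=\prod_{n_p<0}\mathfrak m_p^{-n_p}$. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H^1(B,\Omega^1_B\otimes N_B\otimes\mathcal I)=0$, and
\item $H^1(Y_l,N_l)=0$ for every $l$, where
$N_l=N_B|_{Y_l}\bigl(-\sum_{p\in W\cap Y_l}(1-n_p)p\bigr)$.
\end{enumerate}
Then $H^1(Z,\Omega^1_Z(\log Y)\otimes N)=0$.
\end{lemma}

\begin{proof}
Write $\mathcal F=\Omega^1_Z(\log Y)\otimes N$. Its restriction to $E_p$
is an extension of $\OO(m_p-2-n_p)$ by $\OO(1-n_p)$. Both degrees are at
least $-1$, so $R^1\rho_*\mathcal F=0$ by the theorem on formal
functions. It remains to show that $H^1(B,\rho_*\mathcal F)=0$.

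Consider the sheaf $\mathcal G$ of rational $N_B$-valued one-forms
generated by $\Omega^1_B\otimes N_B\otimes\mathcal I$ and, near the points
of $Y_l$, by the forms $h\,dy/y$. Here $y$ is a local equation of $Y_l$,
and $h$ is a local section of $N_B$ vanishing to order at least $1-n_p$
at each $p\in W\cap Y_l$. As a section of $\Omega_Z^1(\log Y)$, the form
$dy/y$ has a simple pole along $E_p$. Hence
$\mathcal G\subset\rho_*\mathcal F$, with equality outside $W$.

Taking residues gives a surjection $\mathcal G\to\bigoplus_lN_l$. Its
kernel contains $\Omega^1_B\otimes N_B\otimes\mathcal I$, again with
equality outside $W$. Now if $\mathcal A\subset\mathcal A'$ is an
inclusion of coherent sheaves whose quotient has finite support, then
$H^1(\mathcal A)\to H^1(\mathcal A')$ is onto. So by (i) the kernel has
no $H^1$. By (ii) the same holds for $\mathcal G$, and then also for
$\rho_*\mathcal F$.
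\end{proof}

\begin{proposition}\label{prop:S-rigid}
The surface $S$ is rigid.
\end{proposition}

\begin{proof}
By \cref{thm:covers}, \cref{prop:invariant} and Serre duality, it is
enough to prove that
$H^1(Z,\Omega^1_Z(\log D_i)\otimes K_Z\otimes L_i)=0$. By cyclic symmetry
we may take $i=3$.

The map $\rho=(x_1,x_2)\colon Z\to B=\CP^1\times\CP^1$ contracts the
disjoint curves $e_3$, $\ell_3$ and $E_p$, $p\in T$. The images of the
components $D_a$ of $D_3$ have bidegree $(1,1)$. All of them pass through
$\rho(e_3)$ and $\rho(\ell_3)$, and exactly one passes through each point
of $T$. By \eqref{eq:L},
\begin{equation}\label{eq:KL}
 K_Z+L_3=\rho^*\OO(\alpha_1-2,\alpha_2-2)+e_3+\ell_3 .
\end{equation}
We apply \cref{lem:vanishing} with $Y=D_3$. The ideal $\mathcal I$ is
trivial, and (i) holds because
$\OO(\alpha_1-4,\alpha_2-2)\oplus\OO(\alpha_1-2,\alpha_2-4)$ has no
$H^1$. The line bundle in (ii) on the rational curve $\rho(D_a)$ has
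degree $\alpha_1+\alpha_2-4-t_a$, which is at least $-1$ by
\eqref{eq:sparse}.
\end{proof}

\begin{remark}
We now have a rigid simply connected surface of general type for every
admissible triple. All of them are real. Indeed, $x\mapsto1/\bar x$
fixes $A_i$ pointwise and lifts to an antiholomorphic involution of $C_i$
commuting with $\iota_i$, and the product of these lifts preserves $V$.
\end{remark}

\section{Completion of the proof of \cref{thm:main}}\label{sec:completion}

\subsection{A rigid branch curve}

Two known results provide the curve along which we branch. A
\emph{torsion point} is a point of the torus of $Z_0$ whose coordinates
$x_i$ are roots of unity.

\begin{theorem}[Arbarello--Cornalba, Hirschowitz \cite{AC,Hir}]\label{thm:nodal}
For $30$ general points of $\CP^2$ there is exactly one curve of degree
$12$ that is singular at all of them. This curve is irreducible, it has
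ordinary nodes at the $30$ points, and it has no other singularities.
\end{theorem}

\begin{theorem}[Ihara, Serre, Tate; see \cite{Lang}]\label{thm:torsion}
An irreducible curve in $(\C^*)^2$ containing infinitely many points of
finite order is a translate of a one-dimensional subtorus.
\end{theorem}

\begin{lemma}\label{lem:R}
There is a curve $R_0$ as in \cref{thm:nodal} whose set of nodes $T_0$
consists of torsion points of odd order, and such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $R_0$ does not pass through $P_1,P_2,P_3$;
\item each line $P_ip$, $p\in T_0$, contains no other node, and is
transverse to every branch of $R_0$ that it meets;
\item the lines $P_ip$ and $P_jp'$ do not meet on $R_0$ if $p\ne p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are Zariski open conditions on the $30$ points. They can be met:
fix any curve as in \cref{thm:nodal}, choose $P_1,P_2,P_3$ one after the
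other, each off the curve and off finitely many lines, and change
coordinates. Torsion points of odd order are Zariski dense in the torus,
so $30$-tuples of them meet every nonempty open set.
\end{proof}

From now on $R_0$ is fixed. It has geometric genus $25$, so by
\cref{thm:torsion} it contains only finitely many torsion points. Put
$U_i=x_i(T_0)$. Let $W_i$ be the set of roots of unity $a\notin U_i$ for
which the line $x_i=a$ is tangent to $R_0$ or contains a torsion point of
$R_0$. This set is finite.

\begin{lemma}\label{lem:choice}
For every sufficiently large odd $n$ with $U_1\cup U_2\cup U_3\subset\mu_n$
there is an admissible triple such that $U_i\subset A_i$,
$A_i\cap W_i=\emptyset$, and
\begin{equation}\label{eq:chiral}
 A_1\ne\lambda\overline{A_1}\qquad\text{for all }\lambda\in\C^* .
\end{equation}
\end{lemma}

\begin{proof}
Let $w=\max_i|W_i|$ and fix an odd number $b>2w+1$. We take the
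complements $\mu_n\setminus A_i$ of cardinalities $b$, $b+6$ and $b+12$,
containing $W_i\cap\mu_n$ and disjoint from $U_i$. For large $n$ any such
choice is admissible, and the number of choices for $A_1$ is at least a
positive constant times $n^{b-w}$.

If \eqref{eq:chiral} fails, then $\mu_n\setminus A_1$ is invariant under
one of the $n$ involutions $x\mapsto\lambda/x$ of $\mu_n$. Each of these
has exactly one fixed point, so there are at most $n\cdot n^{(b-1)/2}$
such sets. Since $b-w>(b+1)/2$, some choice satisfies \eqref{eq:chiral}.
\end{proof}

We construct $Z$ and $S$ from such a triple, so that $T_0\subset T$. Put
$E_0=\sum_{p\in T_0}E_p$ and $M=6H-E_0$. The proper transform
$R\subset Z$ of $R_0$ is a smooth irreducible curve, and
\begin{equation}\label{eq:R}
 R\sim2M,\qquad R^2=24,\qquad h^0(Z,\OO(R))=1 .
\end{equation}
The last equality is the uniqueness in \cref{thm:nodal}.

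The divisor $D+R$ has normal crossings. Indeed, no line $x_i=a$ with
$a\in A_i$ is tangent to a branch of $R_0$. If two of these lines meet on
$R_0$, they meet at a torsion point. Then both pass through nodes, by the
definition of the $W_i$, and \cref{lem:R} shows that their common point
is a node. At the nodes the blow-up separates all the branches.

\subsection{The double cover}

The curve $\widetilde R=f^{-1}(R)\in|2f^*M|$ is therefore smooth. We
define
\[
 g\colon X\longrightarrow S
\]
to be the double cover branched along $\widetilde R$. Equivalently, $X$
is the fiber product of $S$ with the double cover of $Z$ branched along
$R$. So $\pi=f\circ g$ is a Galois cover with group $G=(\Z/2)^3$. The
divisors $D_1,D_2,D_3,R$ have four distinct inertia groups, which
generate $G$. We have
\[
 2K_X\sim\pi^*\Theta,\qquad\text{where}\qquad\Theta=2K_Z+D+R=\Lambda+R .
\]
Since $R$ is nef, $K_X$ is ample by \cref{prop:ample}. Using
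\eqref{eq:Lambda} and $|T|\le n^2$ we also get
\begin{equation}\label{eq:K2}
 K_X^2=2\Theta^2\ge2\Lambda^2\ge12\bigl(\tfrac34n-2\bigr)^2-2n^2 ,
\end{equation}
which tends to infinity with $n$.

\begin{proof}[Proof of \cref{thm:main}\textup{(a)}]
The smooth curve $\widetilde R$ is nef with positive square, hence
connected. For such a curve, Nori's theorem
\cite[Proposition~3.27]{Nori} states that the kernel of
$\pi_1(S\setminus\widetilde R)\to\pi_1(S)$ is abelian. By
\cref{prop:pi1}, the group $\pi_1(S\setminus\widetilde R)$ is therefore
cyclic, generated by a meridian. The fundamental group of
$X\setminus g^{-1}(\widetilde R)$ is generated by the square of this
meridian, which bounds a disk in $X$. So $\pi_1(X)=1$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}\textup{(b)}]
We show that $X$ is rigid once $n$ is large enough. By \cref{thm:covers},
\[
 H^1(X,T_X)=H^1(S,T_S(-\log\widetilde R))\oplus
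 H^1(S,T_S\otimes f^*M^{-1}).
\]
As $S$ is rigid, the first summand is a quotient of
\[
 H^0(\widetilde R,\OO_{\widetilde R}(\widetilde R))
 =H^0(R,\OO_R(R))\oplus\bigoplus_iH^0(R,\OO_R(R-L_i)).
\]
The first term vanishes by \eqref{eq:R} and $H^1(Z,\OO_Z)=0$. The others
vanish because $(R-L_i)\cdot R=84-12(\alpha_j+\alpha_k)<0$.

The second summand is dual to
\begin{equation}\label{eq:second}
 H^1\bigl(Z,\Omega^1_Z(\log D)\otimes K_Z\otimes M\bigr)\oplus
 \bigoplus_iH^1\bigl(Z,\Omega^1_Z(\log D_i)\otimes K_Z\otimes L_i\otimes M\bigr).
\end{equation}
For the first term of \eqref{eq:second}, we apply \cref{lem:vanishing} to
$Z\to\CP^2$ and $Y=D$. Here $m_p\ge3$ for every $p$, and
\[
 K_Z+M=3H+e_1+e_2+e_3+(E-E_0).
\]
Condition (i) reads $H^1(\CP^2,\Omega^1(3))=0$, which holds. Each of the
lines contains at most one point of $T_0$, so the line bundles in (ii)
have degree at least $2$.

For the other terms we may again take $i=3$, and use
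$\rho\colon Z\to\CP^1\times\CP^1$ with $Y=D_3$. From \eqref{eq:KL} and
$H=F_1+F_2-\ell_3$ we get
\[
 K_Z+L_3+M=\rho^*\OO(\alpha_1+4,\alpha_2+4)+e_3-5\ell_3-E_0 .
\]
The ideal $\mathcal I$ has colength $15+30=45$, independently of $n$. A
subscheme of this length imposes independent conditions on the sections
of $\OO(d_1,d_2)$ when $d_1,d_2\ge44$, so (i) holds for large $n$. The
line bundle in (ii) on $\rho(D_a)$ has degree at least
$(\alpha_1+\alpha_2+8)-6-t_a-1$, which is positive by \eqref{eq:sparse}.
Thus \eqref{eq:second} vanishes.
\end{proof}

\subsection{Antiholomorphic automorphisms}

The first step is an argument of Castelnuovo--Severi type: the curves
fixed by the generators of $G$ are too large for a function of small
degree not to be invariant.

\begin{lemma}\label{lem:descend}
Every antiholomorphic automorphism $c$ of $X$ normalizes $G$.
\end{lemma}

\begin{proof}
From \eqref{eq:Lambda}, \eqref{eq:LambdaD} and \eqref{eq:R} we obtain
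\begin{align*}
 \Theta\cdot F_i&=2\alpha_j+2\alpha_k+8\le2n+8,\\
 \Theta\cdot D_i&\ge2\alpha_i(\alpha_j+\alpha_k-1)
   >\tfrac34n\bigl(\tfrac34n-1\bigr),\\
 \Theta\cdot R&=24(\alpha_1+\alpha_2+\alpha_3)-108>27n-108 .
\end{align*}
As $n\ge53$, it follows that
\begin{equation}\label{eq:CS}
 \Theta\cdot Y>4\,\Theta\cdot F_i\qquad
 \text{for }Y\in\{D_1,D_2,D_3,R\}\text{ and all }i .
\end{equation}

Consider the holomorphic map
$\psi=\overline{x_i\circ\pi\circ c}\colon X\to\CP^1$. Since $c$ preserves
the canonical degree of curves, a fiber of $\psi$ has canonical degree
$K_X\cdot\pi^*F_i=4\,\Theta\cdot F_i$. Let $\gamma\in G$ generate the
inertia group of $Y$. It fixes pointwise the curve $\frac12\pi^*Y$, whose
canonical degree is $2\,\Theta\cdot Y$.

Suppose that $\psi\circ\gamma\ne\psi$. The pull-back of the diagonal by
$(\psi,\psi\circ\gamma)$ is then an effective divisor of canonical degree
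$8\,\Theta\cdot F_i$, and it contains $\frac12\pi^*Y$. As $K_X$ is ample,
this contradicts \eqref{eq:CS}. So $\psi$ is $G$-invariant for each $i$.

It follows that for $\gamma\in G$ the holomorphic automorphism
$c\gamma c^{-1}$ fixes the functions $x_i\circ\pi$. These generate the
function field of $Z=X/G$, so $c\gamma c^{-1}\in G$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
We have proved (a) and (b), together with the ampleness of $K_X$, and
\eqref{eq:K2} shows that $K_X^2$ is unbounded. For (c), suppose that $c$
is an antiholomorphic automorphism of $X$.

By \cref{lem:descend}, $c$ descends to $Z$ and permutes
$D_1,D_2,D_3,R$. These divisors have different numbers of components, so
each of them is preserved, and hence so is the class $\Lambda$. By
\cref{prop:ample}, $c$ permutes the curves $E_p$ and therefore descends
to $Z_0$.

On $Z_0$ it preserves each of the three fibrations $x_i$, together with
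their pairs of singular fibers. It is thus of the form
$x_i\mapsto\lambda_i\bar x_i^{\,\pm1}$, and the relation $x_1x_2x_3=1$
forces the three signs to agree. If the sign is negative, then $c$
exchanges the curves
\[
 e_1=\{x_2=0,\ x_3=\infty\}\qquad\text{and}\qquad
 \ell_1=\{x_2=\infty,\ x_3=0\}.
\]
This is impossible, as the image of $R$ in $Z_0$ is invariant, meets
$\ell_1$ and misses $e_1$. If the sign is positive, then
$A_1=\lambda_1\overline{A_1}$, contrary to \eqref{eq:chiral}.
\end{proof}

\begin{proof}[Proof of \cref{cor:deformation}]
Any surface deformation equivalent to $X$ is minimal of general type, and
its canonical model lies in the same connected component of the Gieseker
moduli space as that of $X$; see \cite{Cat13}. Since $K_X$ is ample, $X$
is its own canonical model. Since its Kuranishi space is a point, it is
an isolated point of the moduli space. So every surface deformation
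equivalent to $X$ is isomorphic to $X$. By \cref{thm:main}(c), such a
surface is not isomorphic to $\overline X$ and has no real structure.
\end{proof}

\end{document}
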